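\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Totally geodesic surfaces and root numbers}
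\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed congruence arithmetic hyperbolic $4$-manifold. We determine the subspace of $H_2(Y,\C)$ spanned by closed totally geodesic surfaces: an automorphic representation contributes to its annihilator exactly when all its quadratic twists have root number $-1$. When the field of definition has even degree, the surfaces span all of $H_2$ at Iwahori level. If moreover the group is split at all finite places, they span asymptotically three quarters of $H_2$ in the principal congruence covers of prime level.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $Y$ be a closed congruence hyperbolic manifold of dimension $p$ attached to a quadratic form. Millson and Raghunathan \cite{MR} showed that totally geodesic submanifolds give non-zero homology classes in suitable covers of $Y$, and Kudla and Millson \cite{KM} related these classes to Siegel modular forms. Bergeron, Millson and Moeglin \cite{BMM} proved an analogue of the Hodge conjecture: in codimension $n<p/3$, the homology of $Y$ is spanned by such classes. They also conjectured that this fails in general for $p=2n$. When $p=4$, their theorem describes $H_3(Y)$, and $H_1(Y)$ is spanned by closed geodesics. There remains the problem of deciding which classes of $H_2(Y)$ are combinations of totally geodesic surfaces.

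In this paper we solve that problem. The only obstruction is a sign, which can be computed place by place.

To state the result, fix a totally real field $F$ of degree $r\geq2$, with ad\`ele ring $\A$. Let $V$ be a quadratic space of dimension $5$ over $F$, of signature $(4,1)$ at one real place $v_0$ and positive definite at the others. Put $G=\SO(V)$ and $K_\infty=\SO(4)\times\SO(5)^{r-1}$. For a compact open subgroup $K\subset G(\A_f)$, the space
\[Y_K=G(F)\backslash G(\A)/K_\infty K\]
is a finite union of closed oriented hyperbolic $4$-orbifolds, which are manifolds if $K$ is small. Every closed arithmetic hyperbolic $4$-manifold is commensurable with one of these. Let
\[Z(K)\subset H_2(Y_K,\C)\]
be the span of the classes of closed oriented immersed totally geodesic surfaces.

Let $D$ be the discrete series representation of $\SO(4,1)$ with the infinitesimal character of the trivial representation. Let $\mathcal A$ be the set of classes of irreducible automorphic representations $\Pi$ of $G(\A)$ with $\Pi_{v_0}\simeq D$ and $\Pi_v$ trivial at the other real places. Matsushima's formula gives a decomposition into isotypic parts
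\[H^2(Y_K,\C)=\bigoplus_{\Pi\in\mathcal A}H^2(Y_K,\C)[\Pi].\]
We write $L(s,\Pi)$ for the complete standard $L$-function, which has degree four, and $\varepsilon(\Pi)=\prod_v\varepsilon(\Pi_v)\in\{\pm1\}$ for its root number. The local factors are those of \cite{LR}, which agree with the factors of the Langlands parameters. A \emph{quadratic character} is a character of $\A^\times/F^\times$ of order at most $2$. We view it as a character of $G(\A)$ through the spinor norm. Call $\Pi$ \emph{obstructed} if
\[\varepsilon(\Pi\otimes\chi)=-1\quad\text{for every quadratic character }\chi.\]

\begin{thm}\label{main}
For every $K$, the annihilator of $Z(K)$ in $H^2(Y_K,\C)$ is the sum of the spaces $H^2(Y_K,\C)[\Pi]$ with $\Pi$ obstructed.
\end{thm}

Our second result evaluates the criterion in two families. The group $G$ can be split at all finite places only if $r$ is even. In that case we fix a compact open subgroup $K(1)$ which is a product of hyperspecial subgroups. For an odd prime $\gp$ of norm $q$, we let $K(\gp)$ be the kernel of the reduction map $K(1)\to\SO_5(\F_q)$.

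\begin{thm}\label{levels}
Suppose that $r$ is even.
\begin{enumerate}
\item If $K=\prod K_v$ and each $K_v$ contains an Iwahori subgroup, then $Z(K)=H_2(Y_K,\C)$. If $G$ is non-split at some odd finite place, these $Y_K$ include manifolds of arbitrarily large volume.
\item If $G$ is split at all finite places, then
\[\lim_{q\to\infty}\frac{\dim Z(K(\gp))}{\dim H_2(Y_{K(\gp)},\C)}=\frac34.\]
\end{enumerate}
\end{thm}

Thus the failure predicted in \cite{BMM} is absent in the first family, and in the second we find its size.

The method of \cite{BMM} detects cohomology classes by poles of $L$-functions. In the middle degree there are no such poles. We show in Section \ref{periods} that the periods over geodesic surfaces are governed instead by the central values $L(\half,\Pi\otimes\chi)$. The hard direction of Theorem \ref{main} therefore requires a non-vanishing \emph{quadratic} twist of an $L$-function of degree four. In degree two such twists were found by Waldspurger \cite{Wa} and Friedberg--Hoffstein \cite{FH}. The difficulty in higher degree is discussed in the introduction of \cite{GI}. In degree four, Li \cite{Li} treats the square of an $L$-function of degree two, and Radziwi\l\l--Yang \cite{RY} obtain twists by Dirichlet characters of unrestricted order.

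We produce the twist in Section \ref{FJ}, by showing that a locally generic cusp form on $\Mp_4$ is globally generic. The Fourier--Jacobi coefficients of such a form have integral weight, so multiplicity one for $\SL_2$ links its Fourier coefficients of different discriminants, and we can move to a square discriminant. This exchange of integral and half-integral weight underlies the Saito--Kurokawa lifting \cite{EZ,PS}, and Saha \cite{Sa} used it to find non-zero coefficients of fundamental discriminant. The use of global packets on a metaplectic group to find non-vanishing twists appears, for $\Mp_2$, in the work of Liu--Xu \cite{LX}. Both theorems are proved in Section \ref{homology}.

Like \cite{BMM}, we use Arthur's classification \cite{Ar}, here with its extensions \cite{GI,Is,Sh}. Our two theorems inherit the dependence of these works on the twisted weighted fundamental lemma. Theorem \ref{generic} does not use the classification.

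\section{Fourier--Jacobi coefficients on $\Mp_4$}\label{FJ}

In this section we prove the non-vanishing result needed later. Fix a non-trivial character $\psi$ of $\A/F$ and put $\psi_c(x)=\psi(cx)$. Automorphic representations are spaces of smooth functions, and local representations at real places are smooth of moderate growth.

Let $e_1,e_2,f_1,f_2$ be a symplectic basis. For a symmetric $2\times2$ matrix $X$ and $A\in\GL_2$, put
\[n(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\qquad
m(A)=\begin{pmatrix}A&0\\0&{}^tA^{-1}\end{pmatrix},\qquad
u(y)=m\begin{pmatrix}1&y\\0&1\end{pmatrix}.\]
Let $N$ be the group of the $n(X)$. The elements $u(y)n(X)$ with $X_{22}=0$ form a Heisenberg group $R$, whose centre $C$ consists of the $n(\diag(x,0))$. It is normalized by the copy of $\SL_2$ acting on $\langle e_2,f_2\rangle$, whose upper unipotent elements are $n_2(x)=n(\diag(0,x))$.

For a genuine cusp form $\varphi$ on $\Mp_4(\A)$ and a symmetric matrix $T$ over $F$, set
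\[\varphi_T(g)=\int_{N(F)\backslash N(\A)}\varphi(n(X)g)\psi(-\tr TX)\,dX.\]
Then
\begin{equation}\label{levi}
\varphi_T(m(\gamma)g)=\varphi_{{}^t\gamma T\gamma}(g)\qquad(\gamma\in\GL_2(F)).
\end{equation}
A cuspidal representation is \emph{globally generic} if, for some $d\in F^\times$, it has a non-zero Fourier coefficient for the character $u(y)n(X)\mapsto\psi(y+dX_{22})$. A local representation is \emph{generic} if it has a non-zero continuous Whittaker functional for such a character, for some $d\in F_v^\times$.

\begin{thm}\label{generic}
Let $\sigma$ be an irreducible genuine cuspidal representation of $\Mp_4(\A)$ whose local components are all generic. Then $\sigma$ is globally generic.
\end{thm}

We need three lemmas. The first is the standard argument about hypercuspidal forms, cf.\ \cite{PS}.

\begin{lem}\label{isotropic}
Let $\sigma$ be cuspidal and not globally generic. If $T$ has a non-zero isotropic vector over $F$, then $\varphi_T=0$ for all $\varphi\in\sigma$.
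\end{lem}

\begin{proof}
By \eqref{levi} we may assume $T_{11}=0$. It then suffices to show that the constant term of $\varphi$ along $C$ vanishes. Expand it along the abelian group $R/C$. The trivial character contributes zero, by cuspidality. The other characters are conjugate under $\SL_2(F)$ to $u(y)n(X)\mapsto\psi(y)$. Expand the coefficient of this character along the group of the $n_2(x)$. The constant term factors through the constant term of $\varphi$ along $N$, and the other terms are Whittaker coefficients. All of these vanish.
\end{proof}

For a place $v$, let $\Omega_v$ be the open set of symmetric matrices $T$ over $F_v$ with $-\det T\in F_v^{\times2}$. For a Schwartz function $f$ on $N(F_v)$, put $\hat f(T)=\int f(X)\psi(\tr TX)\,dX$.

\begin{lem}\label{cutoff}
If $\sigma_v$ is generic, there is an $f$ with $\hat f\in C_c^\infty(\Omega_v)$ and $\sigma_v(f)\neq0$.
\end{lem}

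\begin{proof}
Compose a Whittaker functional with the Weyl element of $\SL_2$. We get a functional $\Lambda\neq0$ such that
\[\Lambda(n(X)\xi)=\psi(\pm X_{12})\,\Lambda(n_2(X_{22})\xi)\qquad(\xi\in\sigma_v).\]
If $\Lambda(\xi)\neq0$, this function of $X$ is a non-zero tempered distribution. Its Fourier transform is supported on the line $T_{11}=0$, $T_{12}=\pm\half$, which lies in $\Omega_v$. Hence $\Lambda(\sigma_v(f)\xi)\neq0$ for some $f$ as in the statement.
\end{proof}

For $a\in F^\times$, let $\omega_a$ be the Weil representation of $R(\A)\rtimes\Mp_2(\A)$ on the Schwartz space $\mathcal S(\A)$. Here $u(y)$ acts by $\phi(t)\mapsto\phi(t+y)$, and $n(X)$ acts as multiplication by $\psi(a(X_{11}+2tX_{12}+t^2X_{22}))$. The Weyl element acts as a multiple of the Fourier transform with kernel $\psi(2att')$.

\begin{lem}\label{unramified}
Let $v$ be an odd finite place at which $\psi$ has conductor $\OO_v$. Let $\tau_v$ be an irreducible infinite-dimensional representation of $\SL_2(F_v)$. If there is a non-zero $\SL_2(\OO_v)$-equivariant map $j:\overline{\omega}_{a,v}\to\tau_v$, then $\tau_v$ is $\psi_{-a}$-generic.
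\end{lem}

\begin{proof}
Put $L=\{t\in F_v:at^2\in\OO_v\}$. Suppose first that $j(\phi)\neq0$ for some $\phi$ supported outside $L$. We may take $\phi$ supported in a small ball around a point $t\notin L$. Then the $n_2(x)$ with $x\in\OO_v$ act on $j(\phi)$ by $\psi(cx)$, where $c=-at^2\notin\OO_v$. A non-zero vector in a smooth representation of $F_v$ has non-zero image in the $\psi_{c'}$-coinvariants for some $c'$, and here necessarily $c'\in c+\OO_v$. Since $v$ is odd, $c'/c$ is a square. So $\tau_v$ is $\psi_{-a}$-generic.

Otherwise $j$ factors through restriction to $L$. Then $n_2(\OO_v)$ acts trivially on the image of $j$. So does its normal closure, which is $\SL_2(\OO_v)$. Thus $\tau_v$ is spherical, and there is a non-zero $\SL_2(\OO_v)$-invariant distribution supported on $L$. Being proportional to its Fourier transform, this distribution is invariant under translation by $L^\perp=\{t:atL\subset\OO_v\}$. Hence $L^\perp\subset L$, which means that $a$ has even valuation. Finally, an infinite-dimensional spherical representation of $\SL_2(F_v)$ is $\psi_c$-generic for every unit $c$, because the spherical Whittaker function on $\GL_2(F_v)$ is non-zero at $\diag(c,1)$.
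\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Suppose that $\sigma$ is not globally generic. Choose a finite set of places $S$ containing the real places, those above $2$ and those where $\sigma$ or $\psi$ is ramified, such that the ring of $S$-integers is principal. Put $K^S=\prod_{v\notin S}\Sp_4(\OO_v)$.

We first find a $K^S$-invariant $\varphi\in\sigma$ and a matrix $T$ with
\begin{equation}\label{start}
\varphi_T(1)\neq0,\qquad T\in\Omega_v\ \text{ for all }v\in S.
\end{equation}
Take $f_v$ as in Lemma \ref{cutoff} for $v\in S$, and a non-zero $K^S$-invariant $\varphi$ in the image of $\prod_{v\in S}\sigma_v(f_v)$. By weak approximation, $\varphi$ is non-zero at some element whose components in $S$ are trivial. By the Iwasawa decomposition and the choice of $S$, we may take this element in $N(\A^S)m(\gamma)^S$ with $\gamma\in\GL_2(F)$. Here the superscript denotes the part outside $S$. So $\varphi_T(m(\gamma)^S)\neq0$ for some $T$. This number has $\prod_{v\in S}\hat f_v(T)$ as a factor, whence $T\in\Omega_v$ for $v\in S$. Replace $T$ by ${}^t\gamma T\gamma$, and translate $\varphi$ by the components of $m(\gamma)^{-1}$ in $S$. By \eqref{levi} we obtain \eqref{start}.

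By Lemma \ref{isotropic}, $a=T_{11}$ is non-zero. Put $b=\det(T)/a$. Then
\begin{equation}\label{square}
-b/a\in F_v^{\times2}\qquad(v\in S).
\end{equation}
For $\varphi'\in\sigma$ and $\phi\in\mathcal S(\A)$, consider the Fourier--Jacobi coefficient
\[J(\varphi',\phi)(g)=\int_{R(F)\backslash R(\A)}\varphi'(hg)\sum_{t\in F}\overline{(\omega_a(hg)\phi)(t)}\,dh.\]
Both factors are genuine, so this is a smooth function of uniform moderate growth on $\SL_2(F)\backslash\SL_2(\A)$. Unfolding the sum over $t$ shows that its $\psi_c$-coefficient at the identity is
\begin{equation}\label{coefficient}
\int_\A\varphi'_{\diag(a,c)}(u(y))\,\overline{\phi(y)}\,dy.
\end{equation}
The span $\mathcal J$ of these functions is stable under $\SL_2(\A)$. By Lemma \ref{isotropic}, \eqref{coefficient} vanishes for $c=0$ and for $c=-a$. So $\mathcal J$ consists of cuspidal functions, and its closure in $L^2$ is a sum of irreducible cuspidal representations. None of them is globally $\psi_{-a}$-generic. Indeed, convolution with a test function followed by the $\psi_{-a}$-coefficient is continuous on $L^2$ and vanishes on $\mathcal J$.

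On the other hand, $\varphi_{\diag(a,b)}(u(T_{12}/a))=\varphi_T(1)\neq0$ by \eqref{levi}. Hence $J(\varphi,\phi)$ has a non-zero $\psi_b$-coefficient for some $\phi=\otimes\phi_v$. Its spectral expansion converges locally uniformly. So there is an irreducible $\tau$ in the closure of $\mathcal J$ such that the projection of $J(\varphi,\phi)$ to $\tau$ has a non-zero $\psi_b$-coefficient.

For $v\in S$, the component $\tau_v$ is $\psi_{-a}$-generic by \eqref{square}. For $v\notin S$, let $\phi_v$ vary and project $J(\varphi,\phi)$ to $\tau$. Since $\varphi$ is $K^S$-invariant, this gives a non-zero $\SL_2(\OO_v)$-equivariant map from $\overline\omega_{a,v}$ to a multiple of $\tau_v$. By Lemma \ref{unramified}, $\tau_v$ is again $\psi_{-a}$-generic.

Conjugating $\tau$ by a diagonal element of $\GL_2(F)$ gives a globally $\psi_{-a}$-generic cuspidal representation $\tau'$. At each place, $\tau_v$ and $\tau'_v$ are $\psi_{-a}$-generic constituents of the same irreducible representation of $\GL_2(F_v)$. They are therefore isomorphic, by uniqueness of Whittaker models. The cuspidal spectrum of $\SL_2$ has multiplicity one \cite[Theorem 4.1.1]{Ra}, so $\tau=\tau'$. This is a contradiction.
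\end{proof}

A \emph{generic parameter} is an isobaric sum $\pi=\boxplus\pi_i$ on $\GL_4(\A)$ of distinct cuspidal representations of symplectic type. We use the following case of the multiplicity formula of \cite{GI}. The hypothesis made there on non-split orthogonal groups is established in \cite{Is}.

\begin{thm}[Gan--Ichino]\label{GIthm}
Let $\pi$ be a generic parameter with $\varepsilon(\pi_i)=1$ for all $i$. For each $v$, let $\sigma_v$ be the theta lift to $\Mp_4(F_v)$, relative to $\psi$, of the generic representation of split $\SO_5(F_v)$ with parameter $\pi_v$. Then $\sigma=\otimes\sigma_v$ is cuspidal automorphic. Its parameter relative to $\psi_d$ is $\pi\otimes\chi_d$, where $\chi_d$ is the character attached to $F(\sqrt d)$.
\end{thm}

Write $D_k$ for the representation of the Weil group of $\R$ induced from $(z/|z|)^k$.

\begin{cor}\label{twist}
Let $\pi$ be as in Theorem \ref{GIthm}, with parameter $D_3\oplus D_1$ at every real place. There is a quadratic character $\chi$ with $\chi_{v_0}=1$ and $L(\half,\pi\otimes\chi)\neq0$.
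\end{cor}

\begin{proof}
At a real place, $\sigma_v$ is a large discrete series, with Harish-Chandra parameter $\pm(\tfrac32,-\half)$ \cite{AB}. So it is generic. At a finite place, $\sigma_v$ is irreducibly induced from a tempered representation twisted by a character \cite[\S5]{GI}, and that representation is generic \cite{GS}. So Theorem \ref{generic} shows that $\sigma$ is globally generic.

By Furusawa's computation of Whittaker coefficients \cite{Fu}, there is then a $d\in F^\times$ such that the theta lift $\Sigma$ of $\sigma$ to split $\SO_5$, relative to $\psi_d$, is non-zero and globally generic. The lifts to $\SO_1$ and split $\SO_3$ vanish. Otherwise almost all local parameters of $\pi\otimes\chi_d$ would contain $|\cdot|^{1/2}$, contrary to the Jacquet--Shalika bound. Hence $\Sigma$ is cuspidal and is the product of the local lifts. The Rallis inner product formula \cite{Ya} gives $L(\half,\pi\otimes\chi_d)\neq0$.

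If $d$ were negative at $v_0$, then $\Sigma_{v_0}$ would be the lift relative to $\psi$ of the contragredient of $\sigma_{v_0}$. This contragredient is not isomorphic to $\sigma_{v_0}$, and the correspondence is bijective \cite{AB}. So $\Sigma_{v_0}$ would differ from the unique generic member of its packet. Thus $\chi=\chi_d$ is trivial at $v_0$.
\end{proof}

\section{Geodesic periods and the theta lifting}\label{periods}

In this section we relate periods over geodesic surfaces to central values. Let $H^2$ be the direct limit of the spaces $H^2(Y_K,\C)$, viewed as a space of harmonic forms. Let $\mathcal N\subset H^2$ be the subspace of forms whose integral over every closed totally geodesic surface is zero. The annihilator of $Z(K)$ is $\mathcal N^K$.

Fix an orthogonal basis $x_1,\dots,x_5$ of $V_{v_0}$, with $x_5$ negative and fixed by $\SO(4)$. The element $\iota=\diag(1,1,1,-1,-1)$ has spinor norm $-1$, normalizes $K_\infty$ and acts on $H^2$. The restriction of $D$ to the identity component of $\SO(4,1)$ is a sum of two representations exchanged by $\iota$. Their lowest $\SO(4)$-types are the two halves of $\wedge^2\C^4$. So the relative Lie algebra cohomology of $D$ in degree $2$ has a basis $e_+,e_-$ with $\iota e_\pm=\pm e_\pm$.

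By Matsushima's formula, $H^2$ is a semisimple $G(\A_f)\times\langle\iota\rangle$-module. Its irreducible submodules are the spaces $\Pi_f\otimes e_\delta$, where $\delta=\pm$ and $\Pi$ is an irreducible space of automorphic forms whose class is in $\mathcal A$. Multiplication by a quadratic character $\chi$ gives an isomorphism of vector spaces
\begin{equation}\label{twisting}
\Pi_f\otimes e_\delta\longrightarrow(\Pi\otimes\chi)_f\otimes e_{\delta\chi_{v_0}(-1)}.
\end{equation}

For $\alpha\in H^2$, let $f_\alpha$ be the function on $G(F)\backslash G(\A)$ obtained by evaluating $\alpha$ on the oriented tangent plane of the hyperbolic plane orthogonal to $x_1,x_2$. Let $U\subset V$ be a totally positive definite plane, and put $H_U=\SO(U^\perp)$. Say that $g\in G(\A)$ is \emph{adapted} to $U$ if $g_{v_0}\langle x_1,x_2\rangle=U_{v_0}$. For such $g$ put
\[P_U(\alpha,g)=\int_{H_U(F)\backslash H_U(\A)}f_\alpha(hg)\,dh.\]
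The element $\iota$ reverses the orientation of our hyperbolic plane, and $g\iota g^{-1}\in H_U(F_{v_0})$. Therefore
\begin{equation}\label{plus}
P_U(\alpha,g)=0\quad\text{if }\iota\alpha=\alpha.
\end{equation}

\begin{lem}\label{annihilator}
A form $\alpha$ lies in $\mathcal N$ if and only if $P_U(\chi\alpha,g)=0$ for all $U$, all adapted $g$ and all quadratic characters $\chi$. In particular, $\mathcal N$ is a submodule of $H^2$.
\end{lem}

\begin{proof}
Consider a geodesic plane in hyperbolic space whose stabilizer in a congruence subgroup of $G(F)$ acts cocompactly on it. A subgroup of finite index in this stabilizer lies in $\SO(2)\times\SO(2,1)$. Its commutator subgroup is Zariski dense in $\SO(2,1)$. The space of vectors fixed by the commutator subgroup is therefore the positive plane on which $\SO(2)$ acts, and this plane is defined over $F$. It follows that the closed totally geodesic surfaces are the images of the orbits $H_U(F_{v_0})^0g$ with $g$ adapted to $U$.

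By strong approximation for $\widetilde H=\Spin(U^\perp)$, the integral of $\alpha$ over such a surface is a non-zero multiple of
\[I(g)=\int_{\widetilde H(F)\backslash\widetilde H(\A)}f_\alpha(hg)\,dh.\]
The function $h\mapsto I(hg)$ on $H_U(\A)$ factors through the quotient by $H_U(F)$ and the image of $\widetilde H(\A)$. By the Hasse--Schilling norm theorem, the spinor norm embeds this compact abelian quotient in $\A^\times/F^\times\A^{\times2}$. So the Fourier coefficients of the function are, up to non-zero factors, the numbers $P_U(\chi\alpha,g)$.
\end{proof}

Let $\Theta_j(\Pi)$ be the theta lift of $\Pi$ to $\Mp_{2j}(\A)$, defined by integration over $G(F)\backslash G(\A)$. It is the sum of the lifts of the automorphic extensions of $\Pi$ to $\mathrm O(V)=G\times\{\pm1\}$. Let $S$ be a finite set containing the real places and those where $G$ or $\Pi$ is ramified. The next statement combines \cite[Theorem 1.1]{GJS} with the tower property and the inner product formula \cite{Ya}.

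\begin{thm}[Ginzburg--Jiang--Soudry, Yamana]\label{theta}
\leavevmode
\begin{enumerate}
\item If $L^S(s,\Pi)$ has a pole at $s=\tfrac52-j$ with $j\in\{0,1\}$, then $\Theta_j(\Pi)\neq0$. If $L^S(\half,\Pi)\neq0$, then $\Theta_2(\Pi)\neq0$.
\item If $\Theta_0(\Pi)=\Theta_1(\Pi)=0$, then $\Theta_2(\Pi)$ is cuspidal. If in addition $\Theta_2(\Pi)\neq0$, then $L(s,\Pi)$ is holomorphic and non-zero at $s=\half$.
\end{enumerate}
\end{thm}

The $\SO(4)$-types of $\mathcal S(V_{v_0})$ are spaces of spherical harmonics, so they do not include the halves of $\wedge^2\C^4$. Hence
\begin{equation}\label{low}
\Theta_0(\Pi)=\Theta_1(\Pi)=0\qquad(\Pi\in\mathcal A).
\end{equation}

\begin{prop}\label{KMprop}
Let $\Pi$ have its class in $\mathcal A$. Some period $P_U(\,\cdot\,,g)$ is non-zero on $\Pi_f\otimes e_-$ if and only if $\Theta_2(\Pi)\neq0$.
\end{prop}

\begin{proof}
Let $\phi_{\rm KM}$ be the Kudla--Millson Schwartz form on $V(F_\infty)^2$. For $\Phi\in\mathcal S(V(\A_f)^2)$, the theta series of $\phi_{\rm KM}\otimes\Phi$ is a closed $2$-form. Integrating it against $\alpha\in\Pi_f\otimes e_-$ gives an element $\vartheta(\alpha,\Phi)$ of $\Theta_2(\Pi)$.

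By \cite{KM}, this is a holomorphic Hilbert--Siegel form of weight $5/2$. Its coefficient at a totally positive definite $T$ vanishes unless $T$ is the Gram matrix of some $z\in V^2$. In that case, with $U$ the span of $z$ and $g_\infty$ adapted to $U$, the coefficient is a non-zero multiple of
\[\int_{H_U(\A_f)\backslash G(\A_f)}\Phi(g^{-1}z)\,P_U(\alpha,g_\infty g)\,dg.\]
There are no other coefficients, since the form is cuspidal by \eqref{low}. The orbit of $z$ is closed, so $g\mapsto\Phi(g^{-1}z)$ can be any test function on $H_U(\A_f)\backslash G(\A_f)$. Thus all periods of $\alpha$ vanish if and only if $\vartheta(\alpha,\Phi)=0$ for all $\Phi$.

At each real place, exactly one extension of $\Pi_v$ to the orthogonal group has a theta lift to $\Mp_4(\R)$ \cite{AB}. By Howe duality \cite{Ho}, there are a unique irreducible representation $\sigma_\infty$ and, up to a scalar, a unique non-zero equivariant map
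\[t_\infty:\mathcal S(V(F_\infty)^2)\otimes\Pi_\infty\longrightarrow\sigma_\infty.\]
Since $\Theta_2(\Pi)$ is cuspidal, it is semisimple. So the global lifting map has the form $t_\infty\otimes t_f$. It follows that some period is non-zero on $\Pi_f\otimes e_-$ if and only if
\[\Theta_2(\Pi)\neq0\quad\text{and}\quad t_\infty(\phi_{\rm KM}\wedge e_-)\neq0.\]

The second condition does not depend on $\Pi$. By \cite{MR}, some totally geodesic surface in some $Y_K$ has a non-zero class. By Lemma \ref{annihilator} and \eqref{plus}, some period is then non-zero on some $\Pi'_f\otimes e_-$. So the second condition holds.
\end{proof}

\section{Geodesic surfaces in homology}\label{homology}

In this section we prove the two theorems of the introduction.

\subsection{The annihilator of the geodesic classes}

At a real place, a representation $\Pi\in\mathcal A$ has parameter $D_3\oplus D_1$, which is unchanged by quadratic twists and has root number $i^4i^2=-1$. At a finite place where $G$ and $\Pi$ are unramified, the parameter is $\xi\oplus\xi^\vee$ with $\xi$ unramified of dimension $2$. Hence, for every local quadratic character $\chi_v$,
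\begin{equation}\label{signs}
\varepsilon(\Pi_v\otimes\chi_v)=\begin{cases}-1&\text{if $v$ is real},\\ +1&\text{if $G$ and $\Pi$ are unramified at $v$}.\end{cases}
\end{equation}
We will use freely that a quadratic character can be prescribed at finitely many places.

\begin{prop}\label{nonvanishing}
Let $\Pi\in\mathcal A$ be unobstructed, and let $\nu\in\{\pm1\}$. There is a quadratic character $\chi$ with $\chi_{v_0}(-1)=\nu$ and $\Theta_2(\Pi\otimes\chi)\neq0$.
\end{prop}

\begin{proof}
By Theorem \ref{theta}, it suffices to arrange $L^S(\half,\Pi\otimes\chi)\neq0$. Here $S$ consists of the real places and those where $G$, $\Pi$ or $\chi$ is ramified.

By \cite{Is,Sh}, $\Pi$ has an elliptic Arthur parameter $\boxplus\,\pi_i\boxtimes S_{d_i}$ of dimension $4$, compatible with its Satake parameters and infinitesimal characters. Here $S_d$ is the irreducible representation of $\SL_2(\C)$ of dimension $d$. If the parameter contained $\eta\boxtimes S_2$ or $\eta\boxtimes S_4$ with $\eta$ a quadratic character, a partial $L$-function of $\Pi\otimes\eta$ would have a pole at $\tfrac32$ or $\tfrac52$. This contradicts Theorem \ref{theta} and \eqref{low}. Two cases remain.

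Suppose first that the parameter is $\mu\boxtimes S_2$, with $\mu$ a self-dual dihedral cuspidal representation of $\GL_2(\A)$. Enlarge $S$ by a finite set independent of $\chi$, outside which $\mu$ is unramified and the Satake parameters match. Then
\[L^S(\half,\Pi\otimes\chi)=L^S(1,\mu\otimes\chi)\,L^S(0,\mu\otimes\chi).\]
The complete $L$-function of $\mu\otimes\chi$ is non-zero at $0$ and $1$, and its local factors are finite at $1$. So it is enough that they be finite at $0$ for $v\in S$.

At a real place the infinitesimal character forces $\mu_v$ to have parameter $D_2$, and the factor is $\Gamma_\C(s+1)$. At a finite place there is a pole only if the parameter of $\mu_v$ contains $\chi_v$. This excludes at most two of the at least four quadratic characters of $F_v^\times$, and it does not happen when $\mu_v$ is unramified and $\chi_v$ is ramified. So a suitable $\chi$ exists, with either sign at $v_0$.

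Suppose now that the parameter is a generic parameter $\pi$. By \cite{Is}, each $\Pi_v$ has Langlands parameter $\pi_v$. Since $\Pi$ is unobstructed, there is a $\chi_1$ with $\varepsilon(\pi\otimes\chi_1)=1$. By \eqref{signs}, this depends only on the components of $\chi_1$ at the finite ramified places of $G$ and $\Pi$. So we may assume $\chi_{1,v_0}(-1)=\nu$.

If $\pi=\pi_1\boxplus\pi_2$, the two signs $\varepsilon(\pi_i\otimes\chi_1)$ are equal. The representations $\pi_i$ of $\PGL_2(\A)$ are discrete series at the real places, and at an unramified place the local sign is $\chi_{1,v}(-1)$. Change $\chi_1$ at one real place other than $v_0$, keeping it fixed at the other real places and at the finite ramified places. By the product formula for $\chi_1(-1)$, both signs change. So we may assume that both are $+1$.

Corollary \ref{twist}, applied to $\pi\otimes\chi_1$, now gives $\chi$ with $\chi_{v_0}(-1)=\nu$ and $L(\half,\pi\otimes\chi)\neq0$. The local factors are finite at $\half$ by the Jacquet--Shalika bound, so $L^S(\half,\Pi\otimes\chi)\neq0$.
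\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Lemma \ref{annihilator} and Proposition \ref{KMprop} with \eqref{twisting} and \eqref{plus}. An irreducible submodule $\Pi_f\otimes e_\delta$ of $H^2$ lies in $\mathcal N$ if and only if
\[\Theta_2(\Pi\otimes\chi)=0\quad\text{for all $\chi$ with }\chi_{v_0}(-1)=-\delta.\]
If $\Pi$ is obstructed, this holds by Theorem \ref{theta}(2), \eqref{low} and the functional equation. If $\Pi$ is unobstructed, it fails by Proposition \ref{nonvanishing}. Since $\mathcal N$ is a submodule of a semisimple module, it is the sum of the isotypic parts of the obstructed $\Pi$. Taking $K$-invariants gives the theorem.
\end{proof}

\begin{rmk}
By \eqref{signs}, $\Pi$ is obstructed if and only if $\varepsilon(\Pi_v\otimes\chi_v)$ is independent of $\chi_v$ at every finite place and $\prod_{v<\infty}\varepsilon(\Pi_v)=(-1)^{r+1}$.
\end{rmk}

\subsection{Iwahori and principal congruence levels}

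From now on $r$ is even. We use the compatibility of the local Langlands correspondence for $G(F_v)$ with parabolic induction \cite{GT,GTa}.

\begin{proof}[Proof of Theorem \ref{levels}(1)]
Let $\Pi\in\mathcal A$ have a non-zero $K$-fixed vector. At each finite place, $\Pi_v$ is a subquotient of a representation induced from an unramified character of a minimal Levi subgroup. So its parameter is trivial on inertia. If $\chi_v$ is ramified, then
\[\varepsilon(\Pi_v\otimes\chi_v)=\varepsilon(\half,\chi_v,\psi_v)^4=\chi_v(-1)^2=1.\]
Take $\chi$ ramified wherever $G$ or $\Pi$ is ramified. By \eqref{signs}, $\varepsilon(\Pi\otimes\chi)=(-1)^r=1$. So $\Pi$ is unobstructed, and Theorem \ref{main} gives $Z(K)=H_2(Y_K,\C)$.

Now let $G$ be non-split at an odd finite place $w$. Only finitely many conjugacy classes of elements $\gamma\in G(F)$ of prime order $\ell$ meet a conjugate of $K$. For each of them we find a place $v$ such that $\gamma$ lies in no Iwahori subgroup of $G(F_v)$. We use the following consequence of the Schur--Zassenhaus theorem: if $v\nmid\ell$, an element of order $\ell$ in an Iwahori subgroup centralizes a maximal split torus. When $G$ is split at $v$, the element then lies in that torus.

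If $\ell$ is odd, take $v\nmid\ell$ such that $G$ is split at $v$ and $F_v$ contains no primitive $\ell$-th root of unity. If $\ell=2$, let $W$ be the $(-1)$-eigenspace of $\gamma$. If the signed discriminant of $W$ is not a square, take an odd $v$ where it is not a square and $G$ is split. This works because an involution in a split torus has a hyperbolic $(-1)$-eigenspace. If the signed discriminant is a square, then $\dim W=4$, because $W$ is definite at some real place. In this case take $v=w$. If $\gamma$ centralized a non-trivial split torus, $W_w$ would be isotropic, hence hyperbolic, and $G$ would be split at $w$.

Shrinking $K_v$ to an Iwahori subgroup at these places makes $Y_K$ a manifold. Doing the same at further places makes its volume arbitrarily large.
\end{proof}

Suppose now that $G$ is split at all finite places, and put $\sG=\SO_5(\F_q)$. A maximal torus $\sT$ of $\sG$ is a product of factors $\sT_i$ of degrees $k_i$, with $\sum k_i=2$. A factor of degree $k$ is either $\F_{q^k}^\times$ or the norm-one subgroup of $\F_{q^{2k}}^\times$ over $\F_{q^k}$. Let $a(\sT)$ be the number of factors of the second kind, and let $t\in\sT$ be the element equal to $-1$ in each factor. There are five classes of tori. Their orders, and those of their Weyl groups $W(\sT)$, are as follows.
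\[
\begin{array}{c|ccccc}
|\sT|&(q-1)^2&q^2-1&(q+1)^2&(q-1)(q+1)&q^2+1\\ \hline
a(\sT)&0&0&2&1&1\\
|W(\sT)|&8&4&8&4&4
\end{array}
\]
A character $\theta=\prod\theta_i$ of $\sT$ in general position defines an irreducible Deligne--Lusztig representation $\rho(\sT,\theta)$ of $\sG$, of dimension $q^4(1+O(1/q))$. Two such representations are isomorphic exactly when the pairs $(\sT,\theta)$ are conjugate \cite{DL}.

\begin{lem}\label{depthzero}
Let $\Pi\in\mathcal A$, and suppose that $\Pi_f^{K(\gp)}$ contains $\rho(\sT,\theta)$. Then $\Pi$ is obstructed if and only if $a(\sT)$ is even and $\theta(t)=-1$.
\end{lem}

\begin{proof}
By \eqref{signs}, $\varepsilon(\Pi\otimes\chi)=\varepsilon(\Pi_\gp\otimes\chi_\gp)$. By \cite{MP}, $\Pi_\gp$ is a subquotient of a representation induced from a depth zero supercuspidal representation of a Levi subgroup, attached to $(\sT,\theta)$. The parameters of these supercuspidal representations are the usual tame ones. This is classical for $\GL_1$, $\GL_2$ and $\SO_3$, and is proved in \cite{Lu} for $\SO_5$.

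Since $\theta$ is in general position, inertia acts through four distinct characters. So the parameter of $\Pi_\gp$ has no monodromy, and it has one summand for each factor $\sT_i$. Let $E_k$ be the unramified extension of $F_\gp$ of degree $k$.

If $\sT_i=\F_{q^k}^\times$, the summand is $\xi\oplus\xi^\vee$, where $\xi$ is induced from a character of $E_k^\times$ given by $\theta_i$ on units. Its root number is $\det\xi(-1)=\theta_i(-1)$. Twisting by $\chi_\gp$ multiplies this by $\chi_\gp(-1)^k$.

If $\sT_i$ is of the second kind, the summand is induced from a character $\xi$ of $E_{2k}^\times$. It is given by $x\mapsto\theta_i(x/\bar x)$ on units and by $-1$ on a uniformizer of $F_\gp$, where the bar denotes conjugation over $E_k$. Let $\beta$ be a unit with $\bar\beta=-\beta$. The character $\xi$ has conductor one, and is the unramified quadratic twist of a character trivial on $E_k^\times$. By the Fr\"ohlich--Queyrut formula \cite{FQ}, the root number is $-\xi(\beta)=-\theta_i(-1)$. Twisting by $\chi_\gp$ multiplies it by $\chi_\gp(N_{E_{2k}/F_\gp}\beta)$. This factor is $1$ if $\chi_\gp$ is unramified. Otherwise it is $-\chi_\gp(-1)^k$, because $\beta^2$ is a non-square unit of $E_k$.

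Since $\sum k_i=2$, we obtain
\[\varepsilon(\Pi\otimes\chi)=\begin{cases}(-1)^{a(\sT)}\theta(t)&\text{if $\chi_\gp$ is unramified},\\ \theta(t)&\text{if $\chi_\gp$ is ramified}.\end{cases}\]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{levels}(2)]
For a set $\mathcal R$ of irreducible representations of $\sG$, put
\[\mathrm{pl}(\mathcal R)=|\sG|^{-1}\sum_{\rho\in\mathcal R}(\dim\rho)^2.\]
We claim that, uniformly in $\mathcal R$, the $\mathcal R$-isotypic part of $H^2(Y_{K(\gp)},\C)$ has dimension
\begin{equation}\label{plancherel}
\bigl(e\cdot\mathrm{pl}(\mathcal R)+o(1)\bigr)\,|\sG|.
\end{equation}
Here $e$ is the orbifold Euler characteristic of $Y_{K(1)}$, which is positive by the Gauss--Bonnet theorem.

Fix a triangulation of the orbifold $Y_{K(1)}$, with local groups $\Gamma_c$. For large $q$ these groups inject into $\sG$, and
\[\sum_i(-1)^iH^i(Y_{K(\gp)},\C)=\sum_c(-1)^{\dim c}\Ind_{\Gamma_c}^{\sG}1\]
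as virtual representations. The $\mathcal R$-isotypic part of $\Ind_{\Gamma_c}^{\sG}1$ has dimension
\[\frac1{|\Gamma_c|}\sum_{\gamma\in\Gamma_c}\ \sum_{\rho\in\mathcal R}\dim\rho\cdot\tr\rho(\gamma).\]
For $\gamma=1$ the inner sum is $\mathrm{pl}(\mathcal R)|\sG|$. For $\gamma\neq1$, Cauchy--Schwarz and orthogonality bound it by $|\sG|^{1/2}|C_\sG(\gamma)|^{1/2}$, where $C_\sG(\gamma)$ is the centralizer. This is $o(|\sG|)$, because the size of the smallest non-trivial conjugacy class of $\sG$ tends to infinity. Finally, the injectivity radius of $Y_{K(\gp)}$ tends to infinity, so its Betti numbers outside the middle degree are $o(|\sG|)$ \cite{ABB}. This proves \eqref{plancherel}.

We have $|\sG|\sim q^{10}$, and all but $O(q)$ characters of $\sT$ are in general position. For fixed $\sT$ and a fixed value of $\theta(t)$, the representations $\rho(\sT,\theta)$ therefore form a set of mass $1/(2|W(\sT)|)+o(1)$. By the table, these sets have total mass $1+o(1)$. Those with $a(\sT)$ even and $\theta(t)=-1$ have total mass
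\[\frac12\Bigl(\frac18+\frac14+\frac18\Bigr)+o(1)=\frac14+o(1).\]
By Theorem \ref{main}, Lemma \ref{depthzero} and \eqref{plancherel}, the annihilator of $Z(K(\gp))$ has relative dimension $\frac14+o(1)$ in $H^2(Y_{K(\gp)},\C)$.
\end{proof}

\end{document}
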